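\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal C}
\newcommand{\Sing}{\mathcal S}
\newcommand{\F}{\mathcal F}
\newcommand{\Jet}{\mathcal J}
\newcommand{\Lop}{\mathcal L}
\newcommand{\Haus}{\mathcal H}
\newcommand{\e}{\varepsilon}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

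\title[Critical sets in a smooth metric]
{A near-quartic lower bound for critical sets\\ of harmonic functions in a smooth metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lin conjectured that the singular set of a solution of an elliptic equation with Lipschitz leading coefficients has $(n-2)$-dimensional measure at most $CN^2$, where $N$ is the frequency. This was recently proved for the Euclidean Laplacian. For every $n\ge3$ we construct a single $C^\infty$ metric, arbitrarily close to the Euclidean one, and harmonic functions $u_j$ of this metric, with doubling indices at most $N_j\to\infty$, such that
$$\Haus^{n-2}\big(\{u_j=|\nabla u_j|=0\}\cap B_{1/2}\big)\ge N_j^{4-o(1)}.$$
Thus for smooth coefficients the conjecture fails with every exponent below four.
\end{abstract}

\maketitle

\section{Introduction}

Let $g$ be a smooth Riemannian metric on $\overline{B_2}\subset\R^n$, $n\ge3$, and let $u$ be a nonconstant solution of $\Delta_gu=0$. We study how large the critical and singular sets
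\begin{equation*}
 \C(u)=\{x:\nabla u(x)=0\},\qquad \Sing(u)=\{x\in\C(u):u(x)=0\}
\end{equation*}
can be in terms of the doubling index
\begin{equation*}
 N(u)=\log\frac{\sup_{B_1}|\nabla u|}{\sup_{B_{1/2}}|\nabla u|}.
\end{equation*}
Balls, gradients and Hausdorff measures are Euclidean. For the Euclidean metric the largest possible measure is of order $N(u)^2$. We show that an arbitrarily small smooth change of the metric can double this exponent.

\begin{theorem}\label{thm:main}
Let $n\ge3$. Every $C^\infty$ neighborhood of the Euclidean metric on $\overline{B_2}$ contains a metric $g$ with the following property. There are numbers $N_j\to\infty$ and functions $u_j\in C^\infty(\overline{B_2})$ such that
\begin{equation}\label{eq:growth}
 \Delta_gu_j=0,\qquad u_j(0)=1,\qquad \sup_{B_2}\big(|u_j|+|\nabla u_j|\big)\le e^{N_j},
\end{equation}
and
\begin{equation}\label{eq:main}
 \Haus^{n-2}\big(\Sing(u_j)\cap B_{1/2}\big)\ge N_j^{4-1/j}.
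\end{equation}
In particular, $N(u_j)\le N_j$, and for this metric the estimate
$\Haus^{n-2}(\C(u)\cap B_{1/2})\le C(1+N(u))^q$ is false for every $q<4$ and every $C$.
\end{theorem}

The inequality $N(u_j)\le N_j$ holds because $u_j$ takes both values $0$ and $1$ in $B_{1/2}$. The other usual measures of growth are controlled as well. By the frequency monotonicity and the three-ball inequality that follow from \cite{GL}, the bounds \eqref{eq:growth} imply that the Almgren frequency of $u_j$ is at most $CN_j$ on every ball contained in $B_1$.

The exponent four comes from a statement about a single differential inequality in $\R^3$. For a $C^2$ function $v$, at points where $\nabla v\neq0$, put $\nu=\nabla v/|\nabla v|$ and
\begin{equation}\label{eq:F}
 \F(v)=\max\big\{\nabla^2v(\nu,\nu)+\nabla^2v(\xi,\xi):\ |\xi|=1,\ \xi\perp\nu\big\}.
\end{equation}
A continuous function $w$ is \emph{admissible} at $x$ if there is a $C^2$ function $v\le w$ near $x$ with $v(x)=w(x)$, $\nabla v(x)\ne0$ and $\F(v)(x)>0$.

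\begin{theorem}\label{thm:profile}
There are absolute constants $\kappa\in(0,1/12]$ and $c_*>0$ for which the following holds, with $w_0(x)=e^{\kappa x_3}$. For every sufficiently small $\mu>0$ there are an admissible function $w_1$ on $\R^3$, equal to $w_0$ outside $B_1$, and finitely many similarities $T_i$ with ratios $r_i$, such that the balls $T_i(\overline{B_3})$ are disjoint and contained in $B_1$,
\begin{equation}\label{eq:copies}
 w_1\circ T_i=a_iw_0+b_i\quad\text{on }B_3,\qquad c_*\mu\le a_i\le\tfrac12,\quad b_i\in\R,
\end{equation}
and
\begin{equation}\label{eq:radii}
 \sum_i r_i\ge c_*\mu^{-4}.
\end{equation}
\end{theorem}

The problem goes back to Lin \cite[Section 3, Conjecture 2]{Lin}; see also \cite[Conjecture 1]{FGJW}.

\begin{conjecture}[F. Lin]\label{conj}
Let $u\not\equiv0$ solve $\dv(A\nabla u)+b\cdot\nabla u+cu=0$ in $B_1$, where $A$ is elliptic and Lipschitz and $b,c$ are bounded. If the frequency of $u$ is at most $N$ on all balls in $B_1$ of a fixed small radius, then
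\begin{equation*}
 \Haus^{n-2}\big(\Sing(u)\cap B_{1/2}\big)\le CN^2,
\end{equation*}
where $C$ depends only on $n$ and the bounds on the coefficients.
\end{conjecture}

Theorem~\ref{thm:main} disproves this in every dimension $n\ge3$, even if $2$ is replaced by any $q<4$ and $C$ is allowed to depend on the operator in an arbitrary way.

We recall what is known. The quadratic bound for harmonic polynomials is due to Hardt and Simon \cite{HS}. For smooth coefficients, Han, Hardt and Lin \cite{HHL} bounded the singular set in terms of the frequency, and the critical set was shown to have locally finite measure in \cite{HHHN}. For Lipschitz coefficients, Naber and Valtorta \cite{NV}, following \cite{CNV}, obtained the bound $C^{N^2}$. For the Euclidean Laplacian, Shen and Zhuge \cite{SZ} proved $\Haus^{n-2}(\C(u)\cap B_{1/2})\le C_nN^2\log^2(N+2)$, and Foster, Greilhuber, Jiang and Wang \cite{FGJW} then removed the logarithm. Both papers indicate an extension to real analytic metrics, and \cite[Remark 1.8]{FGJW} observes that the proof seems to fail for smooth ones.

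In the opposite direction, the upper bound in Yau's nodal conjecture is now known to fail for smooth metrics \cite{OA1,OA2}. Xu, Yau and Zhang \cite{XYZ} showed that the optimal nodal exponent in dimension $d$ has order $(d/\log d)^{2/3}$. These results already bear on Conjecture~\ref{conj}. If $-\Delta\varphi=\lambda^2\varphi$ on $M$, then $\varphi(x)\sin(\lambda s)e^{\sqrt2\lambda t}$ is harmonic on $M\times\R^2$ and is singular wherever its first two factors vanish. In this way \cite{OA1} contradicts the quadratic bound for $n\ge5$, and \cite{OA2} does so by an unspecified small power for $n\ge7$. For large $n$, \cite{XYZ} gives an exponent larger than ours. The content of Theorem~\ref{thm:main} is that two additional powers appear already for $n=3$. We prove no upper bound, and we do not know whether four is the optimal exponent in that dimension.

The proof has three parts. The first is Theorem~\ref{thm:profile}, proved in Section~\ref{sec:profile}. We dig a well in $w_0$ that looks like $r^\delta/\delta$ along a segment, where $r$ is the distance to the segment and $\delta\approx\mu^2$. Its logarithmic slope $r^\delta$ stays of order one through $\mu^{-2}$ dyadic scales. At each of these scales, the small amount of convexity in $\log r$ suffices to dig thin radial wells of strength $\mu$ and total length $\mu^{-2}$. The product of the two numbers gives \eqref{eq:radii}. In Section~\ref{sec:local} we iterate Theorem~\ref{thm:profile} and use the harmonic functions of Section~\ref{sec:phases} to build a solution of a slightly perturbed equation, with a circle of singular points in each ball of the last generation. Finally, singular circles are destroyed by a generic perturbation of the coefficients, so a further argument is needed to place infinitely many such solutions in one metric. This is done in Section~\ref{sec:global} by means of Runge approximation.

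The inequality $\F(v)>0$ is H\"ormander's bracket condition for Carleman weights \cite[Chapter VIII]{Hor}, imposed in one characteristic direction instead of all. The general scheme of Section~\ref{sec:local} is taken from \cite{OA2} (see also \cite{XYZ}): iterate a modification of a logarithmic profile, superpose local solutions at random so that the first jet does not vanish, and absorb the error into two coefficients. Wells transverse to the gradient are also used in \cite{OA2}. Cutting off a harmonic function where another one dominates is a device that goes back to Pli\'s \cite{Plis}. The new ingredients here are the concentration along an axis in Theorem~\ref{thm:profile}, the exact harmonic phases of Lemma~\ref{lem:patch}, and the persistence result, Lemma~\ref{lem:persist}.

\section{Admissible functions and harmonic phases}\label{sec:phases}

Until the end of Section~\ref{sec:global} we work in $\R^3$, and ``harmonic'' refers to the Euclidean Laplacian. We write $z=x_3$ and $r=(x_1^2+x_2^2)^{1/2}$. Admissibility is a local property. It is preserved by similarities of $\R^3$ and by increasing affine changes of the values.

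\begin{lemma}\label{lem:formulas}
Let $v,w$ be $C^2$ functions with nonvanishing gradients, and let $\Phi\in C^2(\R)$ with $\Phi'>0$. Then
\begin{gather}
 |\F(v)-\F(w)|\le C|\nabla^2(v-w)|+C|\nabla^2w|\,\frac{|\nabla(v-w)|}{|\nabla w|},\label{eq:lip}\\
 \F(\Phi(v))=\Phi'(v)\F(v)+\Phi''(v)|\nabla v|^2.\label{eq:comp}
\end{gather}
If $v=v(r,z)$, then for $r>0$,
\begin{equation}\label{eq:cyl}
 |\nabla v|^2\F(v)\ge\Big(v_{rr}+\frac{v_r}r\Big)v_r^2+2v_{rz}v_rv_z+\Big(v_{zz}+\frac{v_r}r\Big)v_z^2 .
\end{equation}
If $v=v(\tau,\vartheta)$, where $\tau=\log|x-y|$ and $\vartheta\in(0,\pi)$ is the angle between $x-y$ and a fixed vector, then
\begin{equation}\label{eq:sph}
 e^{2\tau}\F(v)\ge\frac{v_{\tau\tau}v_\tau^2+2v_{\tau\vartheta}v_\tau v_\vartheta+v_{\vartheta\vartheta}v_\vartheta^2}{v_\tau^2+v_\vartheta^2}+v_\vartheta\cot\vartheta .
\end{equation}
\end{lemma}

\begin{proof}
There is a rotation within $C|\nabla(v-w)|/|\nabla w|$ of the identity that takes one unit normal to the other. Applying it to the pair $(\nu,\xi)$ gives \eqref{eq:lip}. The chain rule gives \eqref{eq:comp}. For \eqref{eq:cyl} and \eqref{eq:sph}, take $\xi$ tangent to the circles of rotation. In the first case $\nabla^2v(\xi,\xi)=v_r/r$. In the second case $e^{2\tau}\nabla^2v(\xi,\xi)=v_\tau+v_\vartheta\cot\vartheta$. The metric of a meridian half-plane is $e^{2\tau}(d\tau^2+d\vartheta^2)$, so $e^{2\tau}\nabla^2v(\nu,\nu)$ equals the quotient in \eqref{eq:sph} minus $v_\tau$.
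\end{proof}

For a cutoff $\chi$, let $Y(\chi)=\supp\chi\cap\supp(1-\chi)$ be its transition set. A \emph{patch} is a triple $(\chi,\phi,\gamma)$ of the following kind. The function $\chi\in C_c^\infty(\R^3)$ takes values in $[0,1]$. In a neighborhood of $\supp\chi$, the complex function $\phi$ and the positive function $\gamma$ are smooth, the vectors $\re\nabla\phi$ and $\im\nabla\phi$ are linearly independent, and
\begin{equation*}
 \Delta(\gamma e^{\Lambda\phi})=0\qquad\text{for every }\Lambda>0 .
\end{equation*}

\begin{lemma}\label{lem:patch}
Let $w$ be admissible in an open set $G$, and let $K\subset G$ be compact. There is a finite list of patches with $\supp\chi\subset G$ such that
\begin{itemize}
\item[(i)] for every $x\in K$, some patch satisfies $x\in\supp\chi$ and $\re\phi(x)>w(x)$;
\item[(ii)] every patch satisfies $\re\phi<w$ on $Y(\chi)$.
\end{itemize}
\end{lemma}

\begin{proof}
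Fix a point of $K$, and let $v$ be as in the definition of admissibility. After a rigid motion and an affine change of the values, we may assume that the point is $0$, that $v(0)=0$ and $\nabla v(0)=e_1$, and that $M=\nabla^2v(0)$ satisfies $M_{11}+M_{22}>0$. For $t>0$ and $b\in\mathbb C$ set
\begin{equation*}
 \zeta=x_1+ix_2,\qquad \eta=\zeta+\frac{z^2}{\bar\zeta-t},\qquad
 \phi=\eta+\frac b2\eta^2,\qquad \gamma=\frac1{|x-te_1|}.
\end{equation*}
If $y=(x-te_1)/|x-te_1|^2$, then $\eta=t+1/(y_1-iy_2)$. Hence $e^{\Lambda\phi}$ is a harmonic function of $y$, and its Kelvin transform $\gamma e^{\Lambda\phi}$ is harmonic near $x=0$. Moreover, $\nabla\phi(0)=e_1+ie_2$ and
\begin{equation*}
 \re\phi=x_1+\tfrac12\re(b\zeta^2)-z^2/t+O(|x|^3).
\end{equation*}
Choose $b$ so that the quadratic form $\re(b\zeta^2)$ is the trace-free part of the upper left $2\times2$ block of $M$. That block of $M-\nabla^2\re\phi(0)$ is then $\frac12(M_{11}+M_{22})I$. The last diagonal entry is $M_{33}+2/t$, and the remaining entries do not depend on $t$. For small $t$ the matrix is positive definite, so $\re\phi<v\le w$ in a small punctured ball about $0$.

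Take $\chi$ supported in this ball and equal to one near $0$, and add a small positive constant to $\phi$, as in Richberg's patching argument \cite{Ric}. Then $\re\phi<w$ still holds on the compact set $Y(\chi)$, while $\re\phi>w$ in a neighborhood of $0$. Finitely many such neighborhoods cover $K$.
\end{proof}

Write $\Jet u=(u,\nabla u)$. Given a patch and $\Lambda>0$, put $f=\gamma e^{\Lambda\phi}$ and
\begin{equation}\label{eq:family}
 f_{\Lambda,\mathbf c}=\re\big(c_0f+c'\cdot\nabla f+c''\cdot(x\times\nabla f)\big),
 \qquad \mathbf c=(c_0,c',c'')\in\mathbb C^7 ,
\end{equation}
where the products are complex bilinear. These functions are harmonic, since $\Delta$ commutes with translations and rotations.

\begin{lemma}\label{lem:jet}
For large $\Lambda$ and every $y\in\supp\chi$, the real linear map $\mathbf c\mapsto\Jet f_{\Lambda,\mathbf c}(y)\in\R^4$ has a right inverse of norm at most $C\Lambda e^{-\Lambda\re\phi(y)}$. Here $C$ depends only on the patch.
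\end{lemma}

\begin{proof}
Write $\nabla f(y)=\Lambda f(y)(p_1+ip_2)$ with $p_1,p_2\in\R^3$. For large $\Lambda$ these vectors are bounded and $|p_1\times p_2|\ge c$. Given $d_1,d_2\in\R^3$, let $c''=(d_1-id_2)/(\Lambda f(y))$. The function $\re\big(c''\cdot((x-y)\times\nabla f)\big)$ has the form \eqref{eq:family}, and its jet at $y$ is $(0,\,p_1\times d_1+p_2\times d_2)$. Every jet $(0,p)$ is obtained in this way with $|d_1|+|d_2|\le C|p|$. Finally, $\re(f/f(y))$ has the jet $(1,\Lambda p_1)$.
\end{proof}

\section{Wells around an axis}\label{sec:profile}

This section contains the proof of Theorem~\ref{thm:profile}. The first lemma inserts a copy of $w_0$ near any point where $\F$ is positive. It uses a logarithmic cutoff, as in Gromov's local flexibility lemma \cite{BH}.

\begin{lemma}\label{lem:insert}
For each $c_0>0$ there is $\kappa\in(0,1/12]$ with the following property. Suppose that $v\in C^3(B_1)$ is admissible and
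\begin{equation*}
 a:=|\nabla v(0)|\ge c_0,\qquad \F(v)(0)\ge c_0,\qquad \|\nabla v\|_{C^2(B_1)}\le1/c_0 .
\end{equation*}
Let $\nu=\nabla v(0)/a$. Then some admissible function in $B_1$ equals $v$ outside $B_{1/2}$ and equals $v(0)+a(e^{\nu\cdot x}-1)$ on $B_{3\kappa}$.
\end{lemma}

\begin{proof}
Let $\rho=3\kappa$ and $D=v(0)+a(e^{\nu\cdot x}-1)-v$. Then $|\nabla^jD|\le C|x|^{2-j}$ for $j\le2$. Let $\chi=\chi_0(\log|x|/\log\rho)$, where $\chi_0$ is smooth, $0\le\chi_0\le1$, $\chi_0=0$ on $(-\infty,\frac12]$ and $\chi_0=1$ on $[1,\infty)$. Thus $\chi=1$ on $B_\rho$, $\chi=0$ outside $B_{\sqrt\rho}$, and $|x|^j|\nabla^j\chi|\le C/|\log\rho|$ for $j=1,2$. On $\overline{B_{\sqrt\rho}}$ the function $\tilde v=v+\chi D$ satisfies
\begin{equation*}
 \nabla\tilde v=a\nu+o(1),\qquad
 \nabla^2\tilde v=(1-\chi)\nabla^2v(0)+\chi\,a\,\nu\otimes\nu+o(1)
\end{equation*}
as $\rho\to0$, uniformly in $v$. Testing with the vector $\xi$ that realizes $\F(v)(0)$ and using \eqref{eq:lip}, we get $\F(\tilde v)\ge c_0-o(1)$ there.
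\end{proof}

The next lemma is the heart of the construction. It produces about $\mu^{-3}$ points at which $\F$ is of order $1/\mu$, and it loses only $\mu^2$ elsewhere. Let
\begin{equation*}
 R=\{1<r<2,\ |z|<1\}.
\end{equation*}
In the rest of this section all constants are absolute.

\begin{lemma}\label{lem:ring}
For small $\mu>0$ there is $v\in C^3(\overline R)$, equal to $\log r$ near $\partial R$, such that
\begin{equation}\label{eq:ring}
 |v|\le1,\qquad |\nabla v|\ge\tfrac13,\qquad |\nabla^jv|\le C\mu^{1-j}\ \ (j=1,2,3),\qquad \F(v)\ge-C\mu^2 .
\end{equation}
Moreover, there are at least $c\mu^{-3}$ disjoint balls $B_\mu(p)\subset R$ with $\F(v)(p)\ge c/\mu$.
\end{lemma}

\begin{proof}
We first replace the distance to the axis by the distance to a point, in many thin horizontal layers. Let $\alpha_0(r,z)\in C_c^\infty(R)$ equal one for $1.2\le r\le1.8$, $|z|\le\frac12$. Let $f$ be smooth and $10$-periodic, with $f(t)=t^2$ for $|t|\le2$. Set
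\begin{equation*}
 v_1=\tfrac12\log\big(r^2+\mu^2\alpha_0(r,z)f(z/\mu)\big).
\end{equation*}
Then $|\partial_r^i\partial_z^j(v_1-\log r)|\le C\mu^{2-j}$ for $i+j\le3$. In particular, $\partial_r^2v_1+r^{-1}\partial_rv_1=O(\mu^2)$, the derivatives $\partial_zv_1$ and $\partial_r\partial_zv_1$ are $O(\mu)$, and $\partial_z^2v_1=O(1)$. Each term on the right of \eqref{eq:cyl} is therefore $O(\mu^2)$, and $v_1$ satisfies \eqref{eq:ring}. For each point $y=(0,0,y_3)$ with $y_3\in10\mu\mathbb Z$ and $|y_3|\le\frac14$,
\begin{equation}\label{eq:layer}
 v_1=\log|x-y|\qquad\text{for }1.2\le r\le1.8,\ |z-y_3|\le2\mu .
\end{equation}

Next we dig radial wells in these layers. Choose at least $1/\mu$ horizontal unit vectors whose mutual angles are at least $3\mu$. For each $y$ and each of these vectors, let $\tau,\vartheta$ be the coordinates in \eqref{eq:sph}, and consider the tube
\begin{equation*}
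 \{1.3\le e^\tau\le1.7,\ \vartheta\le\mu\}.
\end{equation*}
The tubes are disjoint and lie in the layers \eqref{eq:layer}. Let $0\le\alpha_1(\tau)\le1$ be a smooth cutoff supported where $1.3<e^\tau<1.7$ and equal to one where $1.4\le e^\tau\le1.6$. Put $v=v_1$ outside the tubes, and in each tube put
\begin{equation*}
 v=\tau-\beta\mu\,\alpha_1(\tau)^4\big(1-\vartheta^2/\mu^2\big)^4 ,
\end{equation*}
where $\beta\in(0,1)$ will be a small absolute constant. Since $\vartheta^2$ is a smooth function of $x$ in the tube, $v$ is $C^3$. It satisfies $v_\tau=1+O(\mu)$ in the tubes, and the first three bounds in \eqref{eq:ring} hold.

Let $X=\alpha_1^4(1-\vartheta^2/\mu^2)^3\in[0,1]$. In a tube we have
\begin{equation*}
 v_\vartheta=\frac{8\beta X\vartheta}{\mu},\qquad |v_{\tau\tau}|\le C\beta\mu\sqrt X,\qquad
 |v_{\tau\vartheta}|\le C\beta,\qquad |v_{\vartheta\vartheta}|\le\frac{C\beta}\mu .
\end{equation*}
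Since $\vartheta\cot\vartheta\ge\frac12$, it follows from \eqref{eq:sph} that
\begin{equation*}
 e^{2\tau}\F(v)\ge\frac{4\beta X}\mu-C\beta\mu\sqrt X-C\beta^2X-\frac{C\beta^3X}{\mu}
 \ge\frac{2\beta X}{\mu}-C\mu^3 .
\end{equation*}
In the last step we used $C\mu\sqrt X\le X/\mu+C^2\mu^3$ and fixed $\beta$ small. By continuity the estimate also holds for $\vartheta=0$. This proves the last bound in \eqref{eq:ring}, and it gives $\F(v)\ge c/\mu$ on the segment $\{\vartheta=0,\ 1.4\le e^\tau\le1.6\}$. There are at least $c\mu^{-2}$ such segments, at mutual distances larger than $2\mu$. On each of them take points $p$ with spacing $2\mu$.
\end{proof}

\begin{corollary}\label{cor:ring}
There are absolute constants $C_1$ and $\kappa\in(0,1/12]$ such that the following holds for small $\mu$ and $\delta=C_1\mu^2$. If $\omega\in C^3(R)$ and $\|\nabla\omega\|_{C^2(R)}\le\mu^4$, then there is an admissible function $w$ in $R$ that equals $r^\delta/\delta+\omega$ near $\partial R$. In addition, there are at least $c\mu^{-3}$ similarities $T$ of ratio $\kappa\mu$ such that the balls $T(\overline{B_3})\subset R$ are disjoint and
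\begin{equation*}
 w\circ T=a_T\,e^{\kappa z}+b_T\quad\text{on }B_3,\qquad c\mu\le a_T\le C\mu .
\end{equation*}
\end{corollary}

\begin{proof}
Let $\hat v=e^{\delta v}/\delta$, with $v$ from Lemma~\ref{lem:ring}. By \eqref{eq:comp},
\begin{equation*}
 \F(\hat v)=e^{\delta v}\big(\F(v)+\delta|\nabla v|^2\big)\ge\mu^2
\end{equation*}
if $C_1$ is large, and $\F(\hat v)(p)\ge c/\mu$ at the centers $p$. Also $|\nabla\hat v|\ge\frac14$ and $|\nabla^j\hat v|\le C\mu^{1-j}$ for $j=1,2,3$. By \eqref{eq:lip}, adding $\omega$ changes $\F(\hat v)$ by at most $C\mu^3$. Hence $\hat v+\omega$ is admissible, and each function $x\mapsto\mu^{-1}(\hat v+\omega)(p+\mu x)$ satisfies the assumptions of Lemma~\ref{lem:insert} with an absolute $c_0$. Apply that lemma in each ball $B_\mu(p)$, and let $T(x)=p+\kappa\mu\,\Theta x$, where the rotation $\Theta$ takes $e_3$ to $\nu$.
\end{proof}

This fixes $\kappa$, and hence $w_0=e^{\kappa z}$. It remains to create an axis along which the profile looks like $r^\delta/\delta$. The amplitude must not depend on $\delta$. Fix $\alpha\in C_c^\infty(-\frac12,\frac12)$ with $0\le\alpha\le1$ and $\alpha=1$ on $[-\frac14,\frac14]$.

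\begin{lemma}\label{lem:well}
There is an absolute constant $\e\in(0,1)$ such that, for every $0<\delta\le\frac12$, the function
\begin{equation}\label{eq:well}
 w^\delta=w_0+\e\,\alpha(z)^4\alpha(r)\psi(r),\qquad \psi(r)=r+\frac{r^\delta-1}{\delta},
\end{equation}
is admissible on $\R^3$. It equals $w_0$ outside $B_1$.
\end{lemma}

\begin{proof}
Write $w=w^\delta$. We need only consider $|z|\le\frac12$, where $\F(w_0)=\partial_z^2w_0\ge k_0:=\kappa^2/2$. For $r\ge\frac14$ the perturbation is $O(\e)$ in $C^2$, uniformly in $\delta$, so $w$ is admissible there.

Let $0<r<\frac14$ and write $\alpha=\alpha(z)$. If $\alpha=0$, then $w$ and $w_0$ agree to second order at the point. Suppose that $\alpha>0$. The function $m=r\psi'=r+r^\delta$ satisfies
\begin{equation*}
 \sqrt r\le m\le2,\qquad m'\ge1,\qquad |\psi|\le r+\log(1/r)\le C\sqrt m/r .
\end{equation*}
We have $w_r=\e\alpha^4m/r>0$ and
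\begin{equation*}
 w_{rr}+\frac{w_r}r=\frac{\e\alpha^4m'}r\ge\frac{\e\alpha^4}r,\qquad |w_{rz}|\le\frac{C\e\alpha^3m}{r}.
\end{equation*}
By the arithmetic-geometric mean inequality, for small $\e$,
\begin{equation*}
 w_{zz}+\frac{w_r}r\ge k_0+\frac{\e\alpha^4m}{r^2}-C\e\alpha^2|\psi|
 \ge\big(2\sqrt{k_0\e}-C\e\big)\frac{\alpha^2\sqrt m}{r}\ge\frac{\alpha^2\sqrt{k_0\e m}}r .
\end{equation*}
The determinant of the quadratic form in \eqref{eq:cyl} is thus at least $(\sqrt{k_0}\,\e^{3/2}-C\e^2)\alpha^6\sqrt m/r^2$. For small $\e$ the form is positive definite, and $\F(w)>0$.

Finally, consider a point $(0,0,z_0)$. Let $v_0(z)=w_0-\e\alpha(z)^4/\delta$ be the restriction of $w$ to the axis. For $r<\frac14$ we have $w\ge v_0(z)+\e\alpha(z)^4r$. If $\alpha(z_0)=0$, then $v_0$ agrees with $w_0$ to second order at $z_0$ and serves as the function $v$ in the definition of admissibility. If $\alpha(z_0)>0$, take
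\begin{equation*}
 v=v_0(z)+\tfrac12\e\alpha(z_0)^4x_1+Mr^2 .
\end{equation*}
For any $M>0$ this function touches $w$ from below at the point and has nonzero gradient there. The choice $\xi=e_2$ gives $\F(v)\ge2M-|v_0''(z_0)|$ at the point, which is positive for large $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
Let $\delta=C_1\mu^2$ and start with $w^\delta$. For small $\mu$ there are at least $1/\delta$ dyadic numbers
\begin{equation*}
 s=2^{-l}\in[e^{-2/\delta},e^{-1/\delta}],
\end{equation*}
and they satisfy $e^{-2}\le s^\delta\le e^{-1}$. For each $s$ choose at least $1/(8s)$ disjoint rings $x_0+sR$ in $\{r<\frac14,\ |z|<\frac14\}$, with $x_0$ on the axis. Rings with different $s$ are disjoint as well. By \eqref{eq:well}, on $R$ we have
\begin{equation*}
 w^\delta(x_0+sx)=\e s^\delta\Big(\frac{r^\delta}\delta+\omega(x)\Big),\qquad
 \|\nabla\omega\|_{C^2(R)}\le Cs\le\mu^4 .
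\end{equation*}
In every ring replace the expression in parentheses by the function from Corollary~\ref{cor:ring}. The result $w_1$ is admissible, and \eqref{eq:copies} holds with $a_i=\e s^\delta a_T$. A ring of size $s$ contributes at least $c\mu^{-3}$ similarities of ratio $\kappa\mu s$. Each value of $s$ therefore contributes at least $c\mu^{-2}$ to $\sum r_i$, and $\sum r_i\ge c\mu^{-2}/\delta\ge c_*\mu^{-4}$.
\end{proof}

\section{Random superposition and singular circles}\label{sec:local}

By a \emph{singular circle} of $u$ we mean a round circle on which $u$ and $\nabla u$ vanish and $\nabla^2u$ has rank two. Near such a circle $u$ has no other critical points. The notion is unchanged when $u$ is multiplied by a smooth positive function. Our model is the harmonic polynomial
\begin{equation*}
 P=3r^4-24r^2z^2+8z^4-6r^2+12z^2+3 .
\end{equation*}
Since $P_r=12r(r^2-4z^2-1)$ and $P_z=8z(4z^2-6r^2+3)$, the jet $\Jet P$ vanishes exactly on $\{r=1,\ z=0\}$. This is a singular circle, because $P_{rr}=-P_{zz}=24$ and $P_{rz}=0$ on it.

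\begin{proposition}\label{prop:block}
Let $0<q<4$. Let $Q$ be a compact convex set with $B_7\subset Q\subset\{|z|\le7\}$, and let $h\in C^\infty(Q)$ be positive and harmonic. For $\lambda$ in a sequence tending to infinity, there are $u,\sigma,V\in C^\infty(Q)$ such that
\begin{equation}\label{eq:block}
 \dv\big((1+\sigma)\nabla u\big)+Vu=0\qquad\text{in }Q
\end{equation}
and the following hold, with $C$ and $z_0$ independent of $\lambda$.
\begin{itemize}
\item[(i)] The functions $\sigma,V$ vanish for $|z|\ge6$ and tend to zero in $C^\infty(Q)$.
\item[(ii)] We have $u=h$ for $z\le-6$, $u=e^{\lambda(z-z_0)}\cos\lambda x_1$ for $z\ge6$, and $\|u\|_{C^1(Q)}\le e^{C\lambda}$.
\item[(iii)] The function $u$ has finitely many disjoint singular circles in $B_1$ of total length at least $\lambda^q$.
\end{itemize}
\end{proposition}

\begin{proof}
Apply Theorem~\ref{thm:profile} with $\mu$ so small that
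\begin{equation}\label{eq:mu}
 c_*\mu^{-4}>\big(2/(c_*\mu)\big)^q .
\end{equation}
For a large integer $k$ let $\lambda=(2/(c_*\mu))^k$. Constants below may depend on $\mu$, $Q$ and $h$, but not on $k$.

\emph{Step 1: the profile.} Put $\ell_i(t)=a_it+b_i$. For a word $I=(i_1,\dots,i_l)$ of length $|I|=l\le k$, let $T_I=T_{i_1}\circ\dots\circ T_{i_l}$, with ratio $r_I$, and let
\begin{equation*}
 \ell_I(t)=\ell_{i_1}\circ\dots\circ\ell_{i_l}(t)=a_It+b_I .
\end{equation*}
For the empty word both maps are the identity. We have
\begin{equation}\label{eq:words}
 2^k\le\lambda a_I\le\lambda,\qquad |b_I|\le C,\qquad \lambda^{-C}\le r_I\le1 ,
\end{equation}
and there are at most $\lambda^C$ words. Let $w_*$ be the function \eqref{eq:well} with $\delta=\e/2$. Since $w_*(0)=-1$, we can fix $\rho\in(0,\frac13)$ with $w_*<0$ on $\overline{B_{3\rho}}$. Let $G_1=B_3\setminus\bigcup_iT_i(\overline{B_1})$, and define $W$ on $\R^3$ by
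\begin{equation*}
 \begin{aligned}
 W&=w_0&&\text{outside }\overline{B_1},\\
 W\circ T_I&=\ell_I\circ w_1&&\text{on }G_1,\text{ if }|I|<k,\\
 W\circ T_I&=\ell_I\circ w_*&&\text{on }B_3,\text{ if }|I|=k .
 \end{aligned}
\end{equation*}
The definitions agree on overlaps by \eqref{eq:copies}, because $w_1=w_*=w_0$ outside $B_1$.

\emph{Step 2: the pieces.} Apply Lemma~\ref{lem:patch} three times, with the data
\begin{equation*}
 \begin{aligned}
 w&=w_0,& K&=(Q\cap\{|z|\le5\})\setminus B_2,& G&=\{|z|<6\}\setminus\overline{B_1};\\
 w&=w_1,& K&=\overline{B_2}\setminus\textstyle\bigcup_iT_i(B_2),& G&=G_1;\\
 w&=w_*,& K&=\overline{B_2}\setminus B_{3\rho},& G&=B_3\setminus\overline{B_{2\rho}} .
 \end{aligned}
\end{equation*}
The three lists of patches do not depend on $k$. Pair the first list with the empty word, the second with every word of length less than $k$, and the third with every word of length $k$. Each pair $p$ of a patch $(\chi,\phi,\gamma)$ and a word $I$ defines a \emph{random piece}
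\begin{equation*}
 \chi_p=\chi\circ T_I^{-1},\qquad \Psi_p=\lambda\,\ell_I\circ\re\phi\circ T_I^{-1},\qquad
 u_p=e^{\lambda b_I}f_{\lambda a_I,\mathbf c_p}\circ T_I^{-1}.
\end{equation*}
Here we use the notation \eqref{eq:family}, and the vectors $\mathbf c_p$ are independent and uniformly distributed in the unit ball of $\mathbb C^7$.

We add three kinds of \emph{fixed pieces}. Let $\chi_*\in C_c^\infty(B_2)$ equal one near $\overline{B_1}$. Let $\chi_+(z)$ be smooth, zero for $z\le3$, and one for $z\ge\frac72$. The fixed pieces are
\begin{equation*}
 \begin{aligned}
 \chi_p&=\chi_*\circ T_I^{-1},& \Psi_p&=\lambda\ell_I(\tfrac12),& u_p&=e^{\Psi_p}P(\rho^{-1}T_I^{-1}x)\qquad(|I|=k);\\
 \chi_p&=\chi_+(-z),& \Psi_p&=\lambda e^{-4\kappa},& u_p&=e^{\Psi_p}h;\\
 \chi_p&=\chi_+(z),& \Psi_p&=\lambda(e^{4\kappa}+z-4),& u_p&=e^{\Psi_p}\cos\lambda x_1 .
 \end{aligned}
\end{equation*}
Their cutoffs have disjoint supports.

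From now on all statements refer to points of $Q$. Every $u_p$ is harmonic on $\supp\chi_p$, and there are at most $\lambda^C$ pieces. They have the following properties.
\begin{itemize}
\item[(a)] For every $x$, some piece satisfies $x\in\supp\chi_p$ and $\Psi_p(x)\ge\lambda W(x)$.
\item[(b)] On $Y(\chi_p)$ we have $\Psi_p\le\lambda W-c\,2^k$.
\item[(c)] On $\supp\chi_p$ we have $|\Psi_p|\le C\lambda$ and $|\nabla\Psi_p|\le\lambda^C$. For every $m\ge0$, we also have $|\nabla^m\chi_p|\le\lambda^{C_m}$ and $|\nabla^mu_p|\le\lambda^{C_m}e^{\Psi_p}$ there, for all values of $\mathbf c_p$.
\end{itemize}
Indeed, the copies of the sets $K$ cover $Q$ except for $\{|z|>5\}$ and the balls $T_I(B_{3\rho})$ with $|I|=k$. On these exceptional sets (a) holds with a fixed piece, because $0<\partial_zw_0<1$ on $Q$ and $w_*<0$ on $B_{3\rho}$. For random pieces, (b) follows from Lemma~\ref{lem:patch}(ii) and $\lambda a_I\ge2^k$. For fixed pieces it follows from the same bounds on $\partial_zw_0$ and from $w_*=w_0>\frac34$ on $B_2\setminus B_1$. Property (c) follows from \eqref{eq:words}.

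\emph{Step 3: the error.} Set
\begin{equation*}
 u=\sum_p\chi_pu_p,\qquad \Psi(x)=\max\{\Psi_p(x):x\in\supp\chi_p\}.
\end{equation*}
By (a) and (b),
\begin{equation}\label{eq:gap}
 \Psi_p\le\Psi-c\,2^k\qquad\text{on }Y(\chi_p).
\end{equation}
So near any point $x$, the function $\Psi$ is the maximum of those $\Psi_p$ for which $\chi_p=1$ near $x$. As $Q$ is convex, $\Psi$ is Lipschitz with constant $\lambda^C$. The function $\Delta(\chi_pu_p)$ is supported in $Y(\chi_p)$. Hence (c) and \eqref{eq:gap} give
\begin{equation}\label{eq:upper}
 |\nabla^mu|\le\lambda^{C_m}e^\Psi,\qquad |\nabla^m\Delta u|\le\lambda^{C_m}e^{-c2^k}e^\Psi .
\end{equation}

If $|I|=k$, then only one piece is present near $T_I(\overline{B_{2\rho}})$, and $u$ is a positive multiple of $P(\rho^{-1}T_I^{-1}x)$ there. Thus $\Delta u=0$ near this ball, and the ball contains a singular circle of radius $\rho r_I$. By \eqref{eq:radii} and \eqref{eq:mu}, these circles have total length
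\begin{equation*}
 2\pi\rho\Big(\sum_ir_i\Big)^k\ge2\pi\rho\,(c_*\mu^{-4})^k\ge\lambda^q
\end{equation*}
for large $k$. This proves (iii).

\emph{Step 4: the first jet.} Let $Q'=Q\setminus\bigcup_{|I|=k}T_I(B_{2\rho})$. We claim that for some choice of the vectors $\mathbf c_p$,
\begin{equation}\label{eq:lower}
 |\Jet u|\ge\lambda^{-C}e^\Psi\qquad\text{on }Q'.
\end{equation}
Let $Q''$ be the set of $x\in Q'$ for which some random piece satisfies $x\in\supp\chi_p$ and $\Psi_p(x)\ge\Psi(x)-C_2\log\lambda$.

At a point of $Q'\setminus Q''$, the maximum defining $\Psi$ is attained by a fixed piece, whose cutoff equals one nearby. This piece satisfies $|\Jet u_p|\ge ce^{\Psi_p}$, and no other fixed piece is present. The random pieces contribute at most $\lambda^{C-C_2}e^\Psi$ to the jet. We fix $C_2$ large, so that \eqref{eq:lower} holds on $Q'\setminus Q''$ for all choices of the $\mathbf c_p$.

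Now let $x\in Q''$, and let $p$ be a piece as in the definition of $Q''$. Since $\log\lambda=O(k)$, \eqref{eq:gap} shows that $\chi_p=1$ near $x$ when $k$ is large. By Lemma~\ref{lem:jet} and \eqref{eq:words}, the map $\mathbf c_p\mapsto\Jet u_p(x)\in\R^4$ has a right inverse of norm at most $\lambda^Ce^{-\Psi(x)}$. Conditioning on the other vectors, we obtain for $0<t<1$
\begin{equation*}
 \mathbb P\big(|\Jet u(x)|\le2te^{\Psi(x)}\big)\le\lambda^Ct^4 .
\end{equation*}
By \eqref{eq:upper} and the Lipschitz bound for $\Psi$, there is $C_3$ such that
\begin{equation*}
 |\Psi(y)-\Psi(x)|\le1,\qquad |\Jet u(y)-\Jet u(x)|\le te^{\Psi(x)}
 \qquad\text{if }|y-x|\le t\lambda^{-C_3}.
\end{equation*}
The set $Q''$ contains a $t\lambda^{-C_3}$-net of at most $\lambda^Ct^{-3}$ points. The probability that $|\Jet u|\le2te^\Psi$ at some point of the net is at most $\lambda^Ct$. This is less than one for $t=\lambda^{-C_4}$ with $C_4$ large, and \eqref{eq:lower} follows.

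\emph{Step 5: the coefficients.} Fix such a choice. Let $\omega=-\Delta u/|\Jet u|^2$ on $Q'$ and $\omega=0$ on $Q\setminus Q'$. By Step 3 this function is smooth. Put
\begin{equation*}
 \sigma=\omega u,\qquad V=\omega u-\dv(\omega\nabla u).
\end{equation*}
Then
\begin{equation*}
 \dv(\sigma\nabla u)+Vu=\omega\big(|\nabla u|^2+u^2\big)=-\Delta u,
\end{equation*}
which is \eqref{eq:block}. By \eqref{eq:upper} and \eqref{eq:lower}, $|\nabla^m\omega|\le\lambda^{C_m}e^{-c2^k}e^{-\Psi}$. Therefore
\begin{equation*}
 \|\sigma\|_{C^m(Q)}+\|V\|_{C^m(Q)}\le\lambda^{C_m}e^{-c2^k}\longrightarrow0
\end{equation*}
for each $m$, again because $\log\lambda=O(k)$. For $|z|\ge6$ only one fixed piece is present, and its cutoff equals one. This gives (i). Dividing $u$ by $\exp(\lambda e^{-4\kappa})$ and using $|\Psi|\le C\lambda$, we obtain (ii).
\end{proof}

\begin{remark}
If $u$ solves \eqref{eq:block}, then $\tilde u=(1+\sigma)^{1/2}u$ has the same singular circles and solves $\Delta\tilde u+\tilde V\tilde u=0$, where $\tilde V\to0$ in $C^\infty$. So the same growth occurs for the Euclidean Laplacian with a sequence of smooth potentials tending to zero.
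\end{remark}

\section{Persistence of singular circles and the measure estimate}\label{sec:global}

Let $\Omega=B_2\subset\R^3$. To prove Theorem~\ref{thm:main} we insert the solutions of Proposition~\ref{prop:block} one after another. Each insertion perturbs the equation, and the next lemma restores the singular circles of the earlier solutions. It is important that the correction changes only the leading coefficients, and only near those circles.

\begin{lemma}\label{lem:persist}
Let $A$ be a smooth positive definite symmetric matrix on $\overline\Omega$, and let $\Lop=\dv(A\nabla)$. Let $u_1,\dots,u_J\in C^\infty(\overline\Omega)$ satisfy $\Lop u_i=0$. Let $\Gamma_i$ be a finite union of singular circles of $u_i$, where all the circles are disjoint and lie in an open set $O\subset\Omega$. Fix an integer $m\ge2$ and $\eta>0$.

If a smooth symmetric matrix $D$ and a smooth function $V$ vanish on $O$ and are sufficiently small in $C^{m+1}(\overline\Omega)$, then there are a symmetric matrix $E\in C_c^\infty(O)$ and functions $\tilde u_i\in C^\infty(\overline\Omega)$ such that
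\begin{equation}\label{eq:persist}
 \dv\big((A+D+E)\nabla\tilde u_i\big)+V\tilde u_i=0\quad\text{in }\Omega,\qquad \tilde u_i=u_i\quad\text{near }\Gamma_i,
\end{equation}
and $\|E\|_{C^m}+\|\tilde u_i-u_i\|_{C^m}<\eta$ for $i=1,\dots,J$.
\end{lemma}

\begin{proof}
Let $K_i=\{\dist(\cdot,\Gamma_i)\le d\}$ and $O_i=\{\dist(\cdot,\Gamma_i)<2d\}$. We take $d$ so small that the sets $O_i$ consist of solid tori with disjoint closures in $O$, and $\nabla u_i\neq0$ on $K_i\setminus\Gamma_i$. Let $\chi_i$ be a smooth cutoff supported in the interior of $K_i$ and equal to one near $\Gamma_i$.

\emph{Step 1: a local correction.} Suppose that $\Lop\varphi=0$ in $O_i$. The field $A\nabla\varphi$ is divergence free, so it corresponds to a closed $2$-form on $K_i$. The pullback of a $2$-form to $\Gamma_i$ is zero. Hence the homotopy formula for the radial retraction of $K_i$ onto $\Gamma_i$ gives a field $Z$, depending linearly on $\varphi$, with
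\begin{equation*}
 \curl Z=A\nabla\varphi\quad\text{in }K_i,\qquad \|Z\|_{C^{m+1}(K_i)}\le C\|\varphi\|_{C^{m+2}(K_i)} .
\end{equation*}
Set $\tilde u=u_i+(1-\chi_i)\varphi$ and $X=\varphi A\nabla\chi_i-\nabla\chi_i\times Z$. Then
\begin{equation*}
 A\nabla\tilde u+X=A\nabla u_i+\curl\big((1-\chi_i)Z\big)
\end{equation*}
is divergence free in $K_i$. If $\varphi$ is small in $C^1(K_i)$, then $p=\nabla\tilde u$ does not vanish on $\supp\nabla\chi_i$. Define
\begin{equation*}
 E_i(\varphi)=\frac{X\otimes p+p\otimes X-(X\cdot p)I}{|p|^2}
\end{equation*}
on $\supp\nabla\chi_i$, and $E_i(\varphi)=0$ elsewhere. Since $E_i(\varphi)p=X$,
\begin{equation}\label{eq:localfix}
 \dv\big((A+E_i(\varphi))\nabla\tilde u\big)=0\qquad\text{in }O_i .
\end{equation}
The formulas for $Z$, $X$ and $E_i$ make sense for every small $\varphi\in C^{m+2}(K_i)$. They define a smooth map $E_i$ into $C^{m+1}(\overline\Omega)$ with $E_i(0)=0$.

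\emph{Step 2: a right inverse that is small on $K_i$.} Let $\mathcal X_i=\{f\in H^m(\Omega):f=0\text{ in }O_i\}$. We claim that for every $\theta>0$ there is a bounded operator $G_i:\mathcal X_i\to H^{m+2}(\Omega)$ such that $G_if$ has smooth boundary values and
\begin{equation}\label{eq:smallinverse}
 \Lop G_if=f,\qquad \|G_if\|_{C^{m+2}(K_i)}\le\theta\|f\|_{H^m(\Omega)} .
\end{equation}

We use the Runge theorem of Lax \cite{Lax} and Malgrange \cite{Mal}. It states that if $\Lop$ has smooth coefficients in a ball $\Omega'$, and $\Omega'\setminus O_i$ has no compact component, then every solution in $O_i$ is a limit in $C^\infty_{\rm loc}(O_i)$ of solutions in $\Omega'$. (The unique continuation property that it requires holds for $\Lop$; see \cite{GL}.) We apply it after extending $A$ to a slightly larger ball.

Let $G$ be the Dirichlet inverse of $\Lop$ in $\Omega$. By interior estimates, the restriction $Sf=Gf|_{K_i}$ defines a compact operator from $\mathcal X_i$ to $H^{m+4}(K_i)$. By the Runge theorem, its range lies in the closure of the restrictions of solutions that are smooth on $\overline\Omega$. Compactness then gives a finite dimensional space of such restrictions whose orthogonal projection $\Pi$ makes $\|S-\Pi S\|$ as small as we wish. Extend $\Pi Sf$, linearly in $f$, to a solution that is smooth on $\overline\Omega$, and subtract it from $Gf$. Since $H^{m+4}(K_i)\subset C^{m+2}(K_i)$, this proves \eqref{eq:smallinverse}.

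\emph{Step 3: the coupled system.} We look for $f_i\in\mathcal X_i$ such that, with $\varphi_i=G_if_i$,
\begin{equation}\label{eq:system}
 f_i=-\dv\Big(\Big(D+\sum_{j\ne i}E_j(\varphi_j)\Big)\nabla(u_i+\varphi_i)\Big)-V(u_i+\varphi_i),\qquad i=1,\dots,J .
\end{equation}
The right-hand side belongs to $\mathcal X_i$. It is a smooth function of $(f,D,V)\in\prod_i\mathcal X_i\times C^{m+1}\times C^{m+1}$ near the origin, where it vanishes. Its derivative in $f$ at the origin is
\begin{equation*}
 f\longmapsto-\sum_{j\neq i}\dv\big(E_j'(0)[G_jf_j]\,\nabla u_i\big).
\end{equation*}
By \eqref{eq:smallinverse} this operator has norm at most $C\theta$, with $C$ independent of $\theta$. Fix $\theta$ small. For small $D$ and $V$, the implicit function theorem gives a solution of \eqref{eq:system}, which tends to zero with $(D,V)$.

Put $E=\sum_iE_i(\varphi_i)$ and $\tilde u_i=u_i+(1-\chi_i)\varphi_i$. The equation in \eqref{eq:persist} holds in $O_i$ by \eqref{eq:localfix}, and outside $\supp\chi_i$ by \eqref{eq:system}. Each $\varphi_i$ is smooth in $O_i$, so $E$ is smooth. Elliptic regularity then gives $\tilde u_i\in C^\infty(\overline\Omega)$. The smallness in $C^m$ follows from $H^{m+2}(\Omega)\subset C^m(\overline\Omega)$.
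\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix an integer $m_0\ge2$ and a small $\eta\in(0,1)$, and let $t_j=\frac14-2^{-j-1}$ for $j\ge1$. By induction on $J\ge0$ we construct a smooth positive definite symmetric matrix $A_J$ and functions $u_1^J,\dots,u_J^J\in C^\infty(\overline\Omega)$ with the following properties.
\begin{itemize}
\item[(1)] $\dv(A_J\nabla u_j^J)=0$, and $u_j^J$ has a finite union $\Gamma_j\subset B_{1/4}\cap\{t_j<z<t_{j+1}\}$ of disjoint singular circles, which does not depend on $J$.
\item[(2)] On $\overline\Omega\cap\{z\ge t_{J+1}\}$ we have $A_J=h_J^2I$, where $h_J$ is smooth, positive and harmonic.
\end{itemize}
We start with $A_0=I$ and $h_0=1$.

Suppose that stage $J$ is complete, and write $h=h_J$, $j=J+1$ and $m=m_0+J$. A vertical translation and a dilation take $\overline\Omega\cap\{t_j\le z\le t_{j+1}\}$ to a set $Q$ as in Proposition~\ref{prop:block}. Apply the proposition with $q=4-1/(2j)$ and return to the original coordinates. Extend $\sigma$ and $V$ by zero to $\overline\Omega$, and extend $u$ to $z\ge t_{j+1}$ by the formula in (ii). Put $U=u/h$ for $z\ge t_j$ and $U=1$ for $z\le t_j$. Then $U$ is smooth. Since $\Delta h=0$, equation \eqref{eq:block} becomes
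\begin{equation*}
 \dv\big((A_J+D)\nabla U\big)+V'U=0\quad\text{in }\Omega,\qquad
 D=\sigma h^2I,\quad V'=Vh^2+h\dv(\sigma\nabla h).
\end{equation*}
The coefficients $D$ and $V'$ vanish outside $\{t_j<z<t_{j+1}\}$ and tend to zero in $C^\infty(\overline\Omega)$ as $\lambda\to\infty$. The function $U$ has singular circles $\Gamma_j$ located as in (1), and
\begin{equation}\label{eq:birth}
 U(0)=1,\qquad \|U\|_{C^1(\overline\Omega)}\le e^{C_j\lambda},\qquad \Haus^1(\Gamma_j)\ge c_j\lambda^{4-1/(2j)},
\end{equation}
where $c_j,C_j>0$ do not depend on $\lambda$.

For large $\lambda$, apply Lemma~\ref{lem:persist} to $u_1^J,\dots,u_J^J$ with $O=\Omega\cap\{z<t_j\}$. (If $J=0$, take $E=0$.) The operator
\begin{equation*}
 \widetilde\Lop=\dv\big((A_J+D+E)\nabla\big)+V'
\end{equation*}
annihilates $\tilde u_1,\dots,\tilde u_J$. It also annihilates $U$, because $U$ is constant in $O$. Let $H$ solve $\widetilde\Lop H=0$ in $\Omega$ with $H=1$ on $\partial\Omega$. For large $\lambda$ this problem is uniquely solvable. Since $\widetilde\Lop(H-1)=-V'$, Schauder estimates give $H\to1$ in $C^m(\overline\Omega)$. Define
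\begin{equation*}
 A_{J+1}=H^2(A_J+D+E),\qquad u_i^{J+1}=\tilde u_i/H\quad(i\le J),\qquad u_j^{J+1}=U/H .
\end{equation*}
The identity $\dv(A_{J+1}\nabla(v/H))=H\widetilde\Lop v$ gives (1). For $z\ge t_{j+1}$ we have $\widetilde\Lop v=h\Delta(hv)$, so (2) holds with $h_{J+1}=hH$.

We now fix $\lambda=\lambda_j\ge j$ so large that $|H(0)-1|\le\frac15$ and
\begin{equation*}
 \|A_{J+1}-A_J\|_{C^m}+\max_{i\le J}\|u_i^{J+1}-u_i^J\|_{C^m}\le2^{-J-3}\eta .
\end{equation*}
Put $N_j=(C_j+1)\lambda_j$. Let $c_n$ be the volume of the ball of radius $\frac14$ in $\R^{n-3}$, with $c_3=1$. By \eqref{eq:birth}, we may also require that
\begin{equation}\label{eq:final}
 \sup_\Omega\big(|u_j^{J+1}|+|\nabla u_j^{J+1}|\big)\le\tfrac12e^{N_j}-1,\qquad c_n\Haus^1(\Gamma_j)\ge N_j^{4-1/j}.
\end{equation}
This completes the induction.

As $J\to\infty$, the matrices $A_J$ converge in $C^\infty(\overline\Omega)$ to a matrix $A$ with $\|A-I\|_{C^{m_0}}\le\eta$. For each $j$, the functions $u_j^J$ converge in $C^\infty(\overline\Omega)$ to a solution of $\dv(A\nabla u)=0$. This solution vanishes together with its gradient on $\Gamma_j$, and its value at the origin is at least $\frac12$. Divide it by that value and call the result $u_j$. By \eqref{eq:final}, $|u_j|+|\nabla u_j|\le e^{N_j}$ in $\Omega$.

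Finally, regard $u_j$ and $A$ as functions on $\overline{B_2}\subset\R^3\times\R^{n-3}$ that do not depend on the last $n-3$ variables. Put
\begin{equation*}
 \widehat A=A\oplus I_{n-3},\qquad g=(\det\widehat A)^{1/(n-2)}\widehat A^{-1}.
\end{equation*}
Then $\sqrt{\det g}\,g^{-1}=\widehat A$, so $\Delta_gu_j=0$ and \eqref{eq:growth} holds. The set $\Sing(u_j)\cap B_{1/2}$ contains the product of $\Gamma_j$ with the ball of radius $\frac14$ in $\R^{n-3}$, so \eqref{eq:main} follows from \eqref{eq:final}. Taking $m_0$ large and $\eta$ small places $g$ in any prescribed $C^\infty$ neighborhood of the Euclidean metric.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BH} C. B\"ar and B. Hanke, \emph{Local flexibility for open partial differential relations}, Comm. Pure Appl. Math. 75 (2022), 1377--1415.

\bibitem{CNV} J. Cheeger, A. Naber and D. Valtorta, \emph{Critical sets of elliptic equations}, Comm. Pure Appl. Math. 68 (2015), 173--209.

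\bibitem{FGJW} B. Foster, J. Greilhuber, X. Jiang and Z. Wang, \emph{Sharp upper bounds for critical sets of harmonic functions}, arXiv:2612.11442.

\bibitem{GL} N. Garofalo and F.-H. Lin, \emph{Monotonicity properties of variational integrals, $A_p$ weights and unique continuation}, Indiana Univ. Math. J. 35 (1986), 245--268.

\bibitem{HHL} Q. Han, R. Hardt and F.-H. Lin, \emph{Geometric measure of singular sets of elliptic equations}, Comm. Pure Appl. Math. 51 (1998), 1425--1443.

\bibitem{HHHN} R. Hardt, M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof and N. Nadirashvili, \emph{Critical sets of solutions to elliptic equations}, J. Differential Geom. 51 (1999), 359--373.

\bibitem{HS} R. Hardt and L. Simon, \emph{Nodal sets for solutions of elliptic equations}, J. Differential Geom. 30 (1989), 505--522.

\bibitem{Hor} L. H\"ormander, \emph{Linear partial differential operators}, Springer, 1963.

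\bibitem{Lax} P. D. Lax, \emph{A stability theorem for solutions of abstract differential equations, and its application to the study of the local behavior of solutions of elliptic equations}, Comm. Pure Appl. Math. 9 (1956), 747--766.

\bibitem{Lin} F.-H. Lin, \emph{Nodal sets of solutions of elliptic and parabolic equations}, Comm. Pure Appl. Math. 44 (1991), 287--308.

\bibitem{Mal} B. Malgrange, \emph{Existence et approximation des solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de convolution}, Ann. Inst. Fourier 6 (1956), 271--355.

\bibitem{NV} A. Naber and D. Valtorta, \emph{Volume estimates on the critical sets of solutions to elliptic PDEs}, Comm. Pure Appl. Math. 70 (2017), 1835--1897.

\bibitem{OA1} OpenAI, \emph{Smooth counterexamples to Yau's nodal upper bound in dimensions three and four}, preprint, September 2026, \url{https://github.com/openai/math}.

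\bibitem{OA2} OpenAI, \emph{Power-law violations of Yau's nodal upper bound}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{Plis} A. Pli\'s, \emph{On non-uniqueness in Cauchy problem for an elliptic second order differential equation}, Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. 11 (1963), 95--100.

\bibitem{Ric} R. Richberg, \emph{Stetige streng pseudokonvexe Funktionen}, Math. Ann. 175 (1968), 257--286.

\bibitem{SZ} Z. Shen and J. Zhuge, \emph{A near-quadratic bound for critical sets of harmonic functions}, arXiv:2611.29500.

\bibitem{XYZ} L. Xu, S.-T. Yau and C. Zhang, \emph{Nodal sets of Laplace eigenfunctions: sharp exponents in polynomial upper bounds for the Hausdorff measure}, arXiv:2612.37358.

\end{thebibliography}
\end{document}
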